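\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\HJ}{HJ}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Id}{Id}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{An upper bound for the Hales--Jewett numbers, three letters at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah's bound for the Hales--Jewett number $\HJ(t,r)$ applies the tower function once for each letter of the alphabet. We show that one application for every three letters is enough. We also show that a subset of $[3]^n$ of density $\delta$ contains a $d$-dimensional combinatorial subspace once $n$ exceeds a tower of fixed height in $d$ and $1/\delta$; earlier bounds had height growing with $d$. Whether a single tower bounds all the Hales--Jewett numbers remains open.
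\end{abstract}

\maketitle

\section{Introduction}

A \emph{$d$-dimensional subspace} of the grid $[t]^n$ is a function $V:[t]^d\to[t]^n$ such that each coordinate of $V(x_1,\dots,x_d)$ is a constant or one of the variables, and each variable occurs. For instance,
\[
V(x_1,x_2)=(x_1,3,x_2,x_1,1)
\]
is a $2$-dimensional subspace of $[3]^5$. A subspace of dimension $1$ is a \emph{combinatorial line}. By the theorem of Hales and Jewett~\cite{hj}, every $r$-coloring of $[t]^n$ is constant on some $d$-dimensional subspace if $n$ is large enough. We write $\HJ(t,r,d)$ for the least such $n$, and $\HJ(t,r)=\HJ(t,r,1)$. Furstenberg and Katznelson~\cite{fk} proved that the subspace can be found inside any set of fixed positive density.

Let $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. Let $T(n)=\exp_n(1)=2\uparrow\uparrow n$ be the tower function, and let $T^j$ be its $j$-th iterate. The general upper bound on $\HJ(t,r)$ dates from 1988. Shelah~\cite{shelah} passes from $t$ letters to $t+1$ at the cost of one application of $T$, which gives $\HJ(t,2)\le 2\uparrow\uparrow\uparrow(t+O(1))$. See~\cite{cfls} for a study of the lemma behind this step, and~\cite{shelah26} for a recent preprint announcing a bound of the same type in the density theorem.

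Much better bounds are known in a few small cases. Lavrov~\cite{lavrov} proved that $\HJ(4,2)\le10^{11}$, and Mouhib~\cite{mouhib} has lowered this to $67$. Conlon~\cite{conlon} proved that $\HJ(3,r)\le\exp_2(O(r))$. Bhangale, Khot, Liu and Minzer~\cite{bklm} found lines in subsets of $[3]^n$ of density $\delta$ with $n$ a tower of fixed height in $1/\delta$. The usual passage from lines to subspaces turns their bound into a tower of height proportional to $d$.

We prove the following bound for every alphabet.

\begin{theorem}\label{main}
There is an absolute integer constant $C$ such that for all $j\ge0$, $r\ge2$ and $d\ge1$,
\[
\HJ(3j+4,r)\le T^j\big(\exp_5(Cr)\big)
\qquad\text{and}\qquad
\HJ(3j+3,r,d)\le T^j\big(\exp_3(r^{C^d})\big).
\]
In particular, $\HJ(t,2)\le 2\uparrow\uparrow\uparrow\big(\lceil t/3\rceil+O(1)\big)$.
\end{theorem}

Thus a tower of fixed height suffices for four letters, and one application of $T$ suffices for seven. The proof also removes the growth in height from the density theorem for subspaces of $[3]^n$.

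\begin{theorem}\label{density}
There is an absolute constant $C$ such that, for $0<\delta\le\frac12$ and $n\ge\exp_3(\delta^{-C^d})$, every subset of $[3]^n$ of density at least $\delta$ contains a $d$-dimensional subspace.
\end{theorem}

These results fall short of the main open problem, which is to bound $\HJ(t,r)$ using a number of applications of $T$ that does not depend on $t$. For large $t$, Theorem~\ref{main} only divides that number by three. (Inserting Conlon's bound into the proof of Lemma~\ref{shelah-step} would divide it by two.)

Our argument is self-contained, but it borrows several ideas. The two nested regularizations follow the plan of Shkredov~\cite{shkredov} for corners, which was adapted to $[3]^n$ in~\cite{bklm}. Lemma~\ref{inverse} plays the role of the inverse theorem used in~\cite{bklm}. Hiding a few coordinates in a random word, and reading a point as a line, come from Polymath~\cite{polymath}. Inequality~\eqref{holder} is known from the work of Chu~\cite{chu} and Mandache~\cite{mandache}. Lemma~\ref{four} uses the color focusing of Graham and Solymosi~\cite{gs} and Conlon~\cite{conlon}, and Lemma~\ref{shelah-step} is Shelah's step with four letters in place of two.

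\section{Setup}

Everything will follow from one statement about three letters. It finds a family of parallel lines whose density is polynomial in $\delta$, at a polynomial cost in dimension.

\begin{proposition}\label{step}
There is an absolute constant $C_0$ with the following property. Let $0<\delta\le\frac12$, $N\ge1$ and $n\ge(N+1)^{K}$, where $K=\exp_2(\delta^{-C_0})$. If $Y\subseteq[3]^n$ has density at least $\delta$, then there is a subspace $W:[3]\times[3]^N\to[3]^n$ such that
\[
\{w\in[3]^N: W(1,w),W(2,w),W(3,w)\in Y\}
\]
has density at least $\delta^6$.
\end{proposition}

The polynomial density is what matters. It lets us apply the proposition repeatedly without adding an exponential each time.

A \emph{tiling} of $[3]^n$ with \emph{error} $\epsilon$ is a random subspace $V$ such that a uniformly random point $V(u)$ of $V$ is within total variation distance $\epsilon$ of a uniformly random point of $[3]^n$. The dimension may vary from one outcome to another. We \emph{refine} a tiling by choosing, for each outcome $V$, a tiling $V'$ of its domain, and passing to $V\circ V'$. Errors add under refinement. Keeping $N$ coordinates as variables and fixing the others uniformly at random gives a \emph{trivial} tiling, which has error $0$.

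For $a\in[3]$, an \emph{$a$-function} on $[3]^n$ is a function of the set $\{i:x_i=a\}$. If $f$ is an $a$-function, then so is $f\circ V$ for every subspace $V$.

We need two ways of saying that a few random coordinates cannot be noticed.

\begin{lemma}\label{hiding}
Let $I$ be a uniformly random ordered set of $s$ distinct coordinates from $[n]$, and let $x\in[3]^n$ be uniform and independent of $I$.
\begin{enumerate}
\item[(a)] If $x$ is overwritten on $I$ by a word independent of $(x,I)$, the result is within total variation distance $2s/\sqrt n$ of uniform.
\item[(b)] If $F$ maps $[3]^n$ into the unit ball of a Hilbert space, then $\E\|\E(F\mid x_I)-\E F\|^2\le s/n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), we may assume that $s\le\sqrt n$ and that the word is fixed. Writing the letter $a$ at one random position produces the density $3n_a/n$ with respect to the uniform measure, where $n_a$ counts the occurrences of $a$. This density has variance $2/n$, so the distance to uniform is at most $1/\sqrt n$. Writing at $s$ independent positions therefore costs at most $s/\sqrt n$. These positions fail to be distinct with probability at most $s^2/n\le s/\sqrt n$.

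For (b), use the orthogonal decomposition $F=\sum_{S\subseteq[n]}F_S$, for which $\E(F\mid x_I)=\sum_{S\subseteq I}F_S$. Each nonempty $S$ lies in $I$ with probability at most $s/n$.
\end{proof}

Finally, we define the notion of uniformity that we will use. Let $f:[3]^n\to[-1,1]$ and $m=\lfloor n^{1/4}\rfloor$. Choose disjoint $m$-sets $P,Q\subseteq[n]$ uniformly at random, and a uniform word $z$ on the other coordinates. Regard $M(x,y)=f(x,y,z)$ as the kernel of an operator $L^2([3]^Q)\to L^2([3]^P)$, with uniform probability measures on both sides. Put
\[
\|f\|_\square^4=\E\|MM^*\|^2=\E f(x,y,z)f(x',y,z)f(x,y',z)f(x',y',z).
\]
Here and below, $\|\cdot\|$ is the Hilbert--Schmidt norm; in particular, $\|M\|\le1$. Since $\|MM^*\|^{1/2}$ is at least the largest singular value of $M$, we have
\begin{equation}\label{cs}
|\E_{x,y}M(x,y)\phi(x)\psi(y)|\le\|MM^*\|^{1/2}\qquad\text{whenever }|\phi|,|\psi|\le1.
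\end{equation}

\section{Showing that functions can be made uniform}

\subsection{A single function}

We first show that a function which is not uniform has a large mean on many subspaces of polynomial dimension.

\begin{lemma}\label{inverse}
There is an absolute constant $C_1$ with the following property. Let $0<\eta\le\frac12$, $N\ge\eta^{-C_1}$ and $n\ge N^{\eta^{-C_1}}$. If $f:[3]^n\to[-1,1]$ satisfies $\|f\|_\square\ge\eta$, then there is a tiling of dimension $N$ and error at most $1/N$ such that
\[
\E_V\big(\E_u f(V(u))\big)^2\ge\eta^8/100.
\]
\end{lemma}
\begin{proof}
Constants written $O(1)$ are absolute and independent of $C_1$, which is chosen last. Put $L=\lfloor\sqrt m\rfloor$ and $\epsilon=(L/m)^{1/4}$. Both $L$ and $1/\epsilon$ are at least a fixed power of $n$, so they exceed every quantity $N^{\eta^{-O(1)}}$ that appears below.

Choose disjoint random sets $P,Q,I$ of sizes $m,m,L$, and a uniform word $z$ elsewhere. For $w\in[3]^I$, let $M_w$ be the operator with kernel $f(x,y,w,z)$. Write $w^{i,b}$ for $w$ with its $i$-th letter replaced by $b$. Define
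\[
G=\E_wM_wM_w^*,\qquad G'=\E_wM_w^*M_w,\qquad K_{i,b}=\E_wM_{w^{i,b}}M_{w^{i,1}}^*\quad(i\in I,\ b=2,3).
\]

\emph{Step 1: these products hardly depend on $w$.}
Condition on $P$, $Q\cup I$ and $z$. Then $I$ is a random subset of $Q\cup I$, and the kernel of $M_wM_w^*$ is the conditional expectation, given $w$, of
\[
F(y,w)=f(\cdot,y,w,z)\otimes f(\cdot,y,w,z).
\]
Lemma~\ref{hiding}(b) gives $\E\|M_wM_w^*-G\|^2\le\epsilon^4$. Exchanging $P$ and $Q$ gives the same bound for $M_w^*M_w-G'$. For a random $i\in I$, we may condition on $i$ as well and treat $I\setminus\{i\}$ as a random subset of $(Q\cup I)\setminus\{i\}$. This gives the same bound for $M_{w^{i,b}}M_{w^{i,1}}^*-K_{i,b}$.

Since $\E\|M_wM_w^*\|^2=\|f\|_\square^4$, we get $\E\|G\|^2\ge\eta^4-\epsilon^4$. Put $\lambda=\eta^4/4$. By Markov's inequality, with probability at least $\lambda$ the choice of $(P,Q,I,z)$ is \emph{good}, meaning that $\|G\|^2\ge2\lambda$ and that each of the four differences above has mean norm at most $\epsilon$ over $w$ and $i$.

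We will tile $[3]^I$ separately for each $(P,Q,I,z)$, and then choose the letters on $P\cup Q$ uniformly and independently. For choices that are not good we use a trivial tiling. Now fix a good choice. Write $X\approx X'$ if the mean of $\|X-X'\|$ over uniform $w$ and $i$ is at most $\eta^{-O(1)}\epsilon$. The law of $w^{i,b}$ is at most three times the uniform law, so such estimates for $w$ also hold for $w^{i,b}$.

\emph{Step 2: reduction to small orthogonal matrices.}
The operators $G$ and $G'$ are positive semidefinite with trace at most $1$. Each therefore has at most $1/\lambda$ eigenvalues that are at least $\lambda$, and the largest eigenvalue of $G$ is at least $\|G\|^2\ge2\lambda$. Choose an open interval in $(\lambda,2\lambda)$, of length $\lambda^2/3$, that contains no eigenvalue of either operator. Let $\Pi$ and $\Pi'$ be the spectral projections of $G$ and $G'$ above this interval. The rank $\rho$ of $\Pi$ satisfies $1\le\rho\le1/\lambda$.

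We have $GM_w\approx M_wM_w^*M_w\approx M_wG'$. In eigenbases of $G$ and $G'$, each entry of $GM_w-M_wG'$ is the corresponding entry of $M_w$ multiplied by a difference of eigenvalues. For eigenvalues on opposite sides of our interval, that difference has size at least $\lambda^2/3$. Hence
\[
\Pi M_w\approx S_w\approx M_w\Pi',\qquad\text{where }S_w=\Pi M_w\Pi'.
\]
It follows that $S_wS_w^*\approx\Pi G\Pi$ and $S_w^*S_w\approx\Pi'G'\Pi'$. The right-hand sides are at least $\lambda$ on the ranges of $\Pi$ and $\Pi'$. Considering one $w$ for which both errors are less than $\lambda$, we see that $\Pi'$ also has rank $\rho$.

Identify both ranges isometrically with $\mathbb R^\rho$. Put $D=(\Pi G\Pi)^{1/2}$ and $U_w=D^{-1}S_w$. Then
\[
U_wU_w^*\approx\Id,\qquad U_{w^{i,b}}U_{w^{i,1}}^*\approx D^{-1}\Pi K_{i,b}\Pi D^{-1}.
\]
By the first relation and the polar decomposition, there are orthogonal matrices $O_w\approx U_w$. Let $\tau_{i,b}$ be an orthogonal matrix nearest to the right-hand side of the second relation. We obtain
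\begin{equation}\label{cocycle}
O_{w^{i,b}}\approx\tau_{i,b}\,O_{w^{i,1}}\qquad(b=2,3).
\end{equation}

\emph{Step 3: the tiling.}
For $0<\theta\le1$, the pairs of orthogonal $\rho\times\rho$ matrices can be split into at most $(3\rho/\theta)^{2\rho^2}$ classes, each of diameter at most $\theta$ in both components. Take $\theta=N^{-2}$ and apply the pigeonhole principle to the powers of a pair. We find an integer $q_0\le N^{\eta^{-O(1)}}$ such that every pair has a $q$-th power, with $1\le q\le q_0$, whose components are both within $N^{-2}$ of $\Id$.

Next take $\theta=N^{-2}/q_0$, and partition $I$ according to the class of $(\tau_{i,2},\tau_{i,3})$. There are at most $N^{\eta^{-O(1)}}$ parts. Choose a part $I_0$ with probability $|I_0|/L$. If $|I_0|<\sqrt L$, use a trivial tiling; this happens with probability at most $1/N$.

Otherwise, let $q$ be the exponent belonging to some fixed member of $I_0$. For $b=2,3$, every product of $q$ matrices $\tau_{i,b}$ with $i\in I_0$ is then within $2N^{-2}$ of $\Id$. Choose $N$ disjoint ordered $q$-sets in $I_0$ uniformly at random, and fix the other letters on $I$ uniformly. For $u\in[3]^N$, let $w(u)$ be the word which has the letter $u_j$ on the $j$-th of these sets. By Lemma~\ref{hiding}(a), this is a tiling of $[3]^I$ with error at most $2Nq_0L^{-1/4}\le1/N$.

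\emph{Step 4: the matrix $O_{w(u)}$ is almost constant.}
Walk from $w(1,\dots,1)$ to $w(u)$ by changing one letter at a time, finishing each $q$-set before starting the next. There are at most $Nq_0$ steps. Fix $I_0$, $u$ and one step. The coordinate $i$ changed at that step is uniform in $I_0$. Given $i$, Lemma~\ref{hiding}(a) shows that the remaining letters are within total variation distance $O(Nq_0L^{-1/4})$ of uniform. We chose $I_0$ in proportion to its size, so the expected sum of the errors in~\eqref{cocycle} along the walk is at most
\[
Nq_0\,\eta^{-O(1)}\big(\epsilon+Nq_0L^{-1/4}\big)\le1/N.
\]
The product of all the matrices $\tau_{i,b}$ along the walk is within $2/N$ of $\Id$. Also $U_w\approx O_w$, and $w(u)$ is within $1/N$ of uniform. Allowing for the small parts as well, we conclude that the expected distance from $\E_uU_{w(u)}$ to the orthogonal matrix $O_{w(1,\dots,1)}$ is at most $\eta^{-O(1)}/N\le\frac14$.

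An orthogonal matrix has norm at least $1$, and
\[
\|\E_uM_{w(u)}\|\ge\|D\E_uU_{w(u)}\|\ge\sqrt\lambda\,\|\E_uU_{w(u)}\|.
\]
For a good choice, the expectation of
\[
\|\E_uM_{w(u)}\|^2=\E_{x,y}\big(\E_uf(x,y,w(u),z)\big)^2
\]
is therefore at least $\lambda/2$. Good choices have probability at least $\lambda$, and $\lambda^2/2\ge\eta^8/100$.
\end{proof}

\subsection{Several functions at once}

For a function $f$ on a grid, write $f^\circ=f-\E f$.

\begin{lemma}\label{uniform}
There is an absolute constant $C_2$ with the following property. Let $f_1,\dots,f_k:[3]^n\to[0,1]$ and $0<\eta\le\frac12$. Suppose that $N\ge(k/\eta)^{C_2}$ and $\log n\ge2^{(k/\eta)^{C_2}}\log N$. Then there is a tiling of dimension at least $N$ and error at most $N^{-1/2}$ such that, with probability at least $1-\eta$,
\[
\|(f_j\circ V)^\circ\|_\square\le\eta\qquad\text{for every }j.
\]
\end{lemma}
\begin{proof}
Let $s_0=\lceil200k\eta^{-9}\rceil+1$, $a=\lceil\eta^{-C_1}\rceil$ and $N_s=N^{a^{s_0-s}}$. Then $n\ge N_0$ if $C_2$ is large. We start with the identity subspace. After $s$ steps, we will have a tiling of dimension at least $N_s$ and error at most $s/N$.

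Suppose that the conclusion fails for this tiling. For each outcome $V$ with $\|(f_j\circ V)^\circ\|_\square>\eta$ for some $j$, apply Lemma~\ref{inverse} to one such function, with dimension $N_{s+1}$.

If $V'$ is any tiling with error at most $1/N$, and $f$ takes values in $[0,1]$, then expanding the square gives
\[
\E_{V'}(\E f\circ V')^2\ge(\E f)^2+\E_{V'}(\E f^\circ\circ V')^2-4/N.
\]
Our refinement therefore increases $\sum_j\E_V(\E f_j\circ V)^2$ by at least $\eta^9/100-4k/N\ge\eta^9/200$. This sum lies in $[0,k]$, so the process stops after fewer than $s_0$ steps. The final error is at most $s_0/N\le N^{-1/2}$.
\end{proof}

\section{Showing that a dense set contains many parallel lines}

\subsection{Counting lines}

We describe a line $\ell$ in $[3]^n$ by a word over $\{1,2,3,*\}$, where $\ell(a)$ is obtained by replacing $*$ with $a$. Choose such a word as follows. Pick twelve disjoint blocks of size $m=\lfloor n^{1/4}\rfloor$ uniformly at random, and then fill in all coordinates independently.
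\begin{itemize}
\item There is a block $B_{a,b}$ for each $a\in\{1,2,3,*\}$ and $b\in[3]$ with $a\ne b$. Each of its letters is $a$ with probability $\frac13$, and $b$ otherwise.
\item There is a block $B_a$ for each $a\in[3]$. Its letters are uniform in $\{1,2,3,*\}\setminus\{a\}$.
\item Outside the blocks, the letters are uniform in $[3]$.
\end{itemize}
By Lemma~\ref{hiding}(a), each $\ell(a)$ is within total variation distance $O(n^{-1/4})$ of uniform. The word contains no $*$ with probability at most $(2/3)^m$. Define
\[
\Lambda(f_1,f_2,f_3)=\E f_1(\ell(1))f_2(\ell(2))f_3(\ell(3)),\qquad\Lambda(f)=\Lambda(f,f,f).
\]
The blocks $B_{a,b}$ let us estimate $\Lambda$ on structured functions.

\begin{lemma}\label{count}
For each $a\in[3]$, let $c_a$ be an $a$-function on $[3]^n$ taking at most $R$ values. Suppose that $\|f^\circ\|_\square\le\eta$ whenever $f$ is the indicator of a level set of some $c_a$. If $g=\Gamma(c_1,c_2,c_3)$, where $\Gamma$ takes values in $[0,1]$, then
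\[
\Lambda(g)\ge(\E g)^4-O\big(R^6(\eta+n^{-1/16})\big).
\]
\end{lemma}
\begin{proof}
Let $X_a$ and $H$ be the sets of positions of $a$ and of $*$ in the random word. Put $\xi_a=c_a(X_a)$ and $\xi_a'=c_a(X_a\cup H)$. We claim that these six variables are almost independent, and that $\xi_a$ and $\xi_a'$ each have almost the law of $c_a$ at a uniform point.

The probability that they take six given values is the mean of a product of six indicators. We replace these indicators by their uniform means one at a time, starting with the three primed ones.

Consider the indicator $f$ belonging to $\xi_1'$. Condition on the blocks, and on all letters except those in $B_{*,2}$ and $B_{*,3}$. Then $X_1$ is fixed. The sets $X_2$ and $X_3\cup H$ depend only on the letters in $B_{*,2}$, and the sets $X_3$ and $X_2\cup H$ depend only on those in $B_{*,3}$. So~\eqref{cs} applies to the kernel $f^\circ(X_1\cup H)$.

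Each coordinate of these two blocks lies in $X_1\cup H$ with probability $\frac13$, just as for the positions of $1$ in a uniform word. Outside the two blocks, $\ell(1)$ is within $O(n^{-1/4})$ of uniform. By H\"older's inequality, the replacement costs at most
\[
\big(\|f^\circ\|_\square^4+O(n^{-1/4})\big)^{1/4}\le\eta+O(n^{-1/16}).
\]
The other primed indicators are treated symmetrically.

Once these are gone, treat $\xi_1$ in the same way, using $B_{1,2}$ and $B_{1,3}$. This is possible because $X_2$ depends only on the first of these blocks, $X_3$ depends only on the second, and $X_1$ is the set of positions of $1$ in $\ell(2)$. The variables $\xi_2$ and $\xi_3$ are again symmetric. This proves the claim, with total variation error $O(R^6(\eta+n^{-1/16}))$.

Now let the variables be exactly independent, and let $\Gamma_a$ be the average of $\Gamma$ over its $a$-th argument. Up to the error above, $\E g=\E\Gamma$ and
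\[
\Lambda(g)=\E\Gamma(\xi_1',\xi_2,\xi_3)\Gamma(\xi_1,\xi_2',\xi_3)\Gamma(\xi_1,\xi_2,\xi_3')=\E\Gamma_1\Gamma_2\Gamma_3.
\]
With the convention $0/0=0$, we have $\E(\Gamma/\Gamma_a)\le1$. H\"older's inequality gives
\begin{equation}\label{holder}
(\E\Gamma)^4\le\E(\Gamma\,\Gamma_1\Gamma_2\Gamma_3)\prod_{a=1}^3\E(\Gamma/\Gamma_a)\le\E\Gamma_1\Gamma_2\Gamma_3,
\end{equation}
as required.
\end{proof}

The blocks $B_a$ let us find new structure when the count is wrong.

\begin{lemma}\label{witness}
Let $f,g:[3]^n\to[0,1]$. There is a tiling of dimension $m$ and error $O(n^{-1/4})$, together with a function $\phi_V$ on $[3]^m$ for each outcome, such that
\[
\E_V\big|\E_u(f-g)(V(u))\,\phi_V(u)\big|\ge\tfrac13|\Lambda(f)-\Lambda(g)|.
\]
Each $\phi_V$ is a product of a $\{0,1\}$-valued $b$-function and a $\{0,1\}$-valued $c$-function, with $b\ne c$.
\end{lemma}
\begin{proof}
Write $\Lambda(f)-\Lambda(g)$ as a telescoping sum of three terms. Suppose, by symmetry, that the largest in absolute value is $\Lambda(f-g,f_2,f_3)$, where $f_2,f_3\in\{f,g\}$.

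Condition on the blocks and on all letters outside $B_1$. Then $\ell(1)$ is a uniform point $V(u)$ of a subspace $V$ whose variables are the coordinates in $B_1$. This is our tiling. Under the same conditioning, $\ell(2)$ depends only on the positions of $3$ in $u$, and $\ell(3)$ only on the positions of $2$. Thus $f_2(\ell(2))$ is a $3$-function of $u$, and $f_3(\ell(3))$ is a $2$-function. Each is an average of the indicators of its superlevel sets. For each outcome, choose the pair of superlevel sets with the largest absolute correlation.
\end{proof}

\subsection{Proof of Proposition~\ref{step}}

Identify $Y$ with its indicator. Put
\[
s_0=\lceil1000\delta^{-8}\rceil+1,\qquad R=2^{s_0},\qquad\eta=\frac{\delta^4}{C_3R^6},\qquad N_*=(N+1)^{\lceil1/\eta\rceil},
\]
where $C_3$ is a large absolute constant. All the subspaces below will have dimension at least $N_*$, which exceeds every fixed power of $1/\eta$ that we need.

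We maintain a tiling in which each outcome $V$ carries three functions $c_1,c_2,c_3$ on its domain. After $s$ rounds, $c_a$ is an $a$-function taking at most $2^s$ values. Initially $V$ is the identity and the $c_a$ are constant. When the tiling is refined, the $c_a$ are pulled back.

Write $Y_V=Y\circ V$ and $g_V=\E(Y_V\mid c_1,c_2,c_3)$. The \emph{energy} is
\begin{equation}\label{energy}
\E_V\E_ug_V^2=\E_V\max_g\E_u(2Y_Vg-g^2)\in[0,1],
\end{equation}
where the maximum is over real functions $g$ of $(c_1,c_2,c_3)$. A refinement with error $\epsilon$ lowers the energy by at most $O(\epsilon)$, because the pullback of the old $g_V$ is admissible in the maximum.

Each round has two parts. First, for each $V$, apply Lemma~\ref{uniform} to the indicators of the level sets of $c_1,c_2,c_3$. There are at most $3R$ of them. If the refined tiling satisfies
\begin{equation}\label{stop}
\E_V|\Lambda(Y_V)-\Lambda(g_V)|\le\delta^4/10,
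\end{equation}
then stop.

Otherwise, refine each $V$ by applying Lemma~\ref{witness} to $Y_V$ and $g_V$. On each new outcome, append the two factors of $\phi$ to the corresponding functions $c_a$. Let $g$ be the pullback of $g_V$, and let $\beta$ be the correlation with $\phi$ on that outcome. Using $g+\beta\phi$ in~\eqref{energy} in place of $g$ gains at least $\beta^2$. By the Cauchy--Schwarz inequality, the whole round increases the energy by at least
\[
(\delta^4/30)^2-O(N_*^{-1/4})\ge\delta^8/1000.
\]
So we stop within $s_0$ rounds.

Each round divides the logarithm of the dimension by at most $O(2^{(3R/\eta)^{C_2}})$. To keep every dimension at least $N_*$, it is therefore enough that
\[
\frac{\log n}{\log(N+1)}\ge\lceil1/\eta\rceil\cdot O\big(2^{(3R/\eta)^{C_2}}\big)^{s_0}.
\]
The right-hand side is at most $\exp_2(\delta^{-C_0})$ for a suitable $C_0$.

When we stop, the tiling has error $O(s_0N_*^{-1/4})$, so $\E_V\E_uY_V\ge0.99\delta$. With probability at least $1-\eta$, Lemma~\ref{count} applies to $g_V$. Together with~\eqref{stop} and Jensen's inequality, this gives
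\[
\E_V\Lambda(Y_V)\ge(0.99\delta)^4-\delta^4/10-\eta-O\big(R^6(\eta+N_*^{-1/16})\big)\ge\delta^4/2.
\]
Words without a $*$ contribute less than $\delta^4/4$. We can therefore fix $V$, the twelve blocks, and letters on the blocks that include a $*$, so that a fraction at least $\delta^4/4\ge\delta^6$ of the words outside the blocks give a line inside $Y$. At least $N$ coordinates lie outside the blocks. By averaging, we can fix all but $N$ of them without lowering this fraction. The variable $*$ and the remaining $N$ coordinates form the subspace $W$. \qed

\section{Completing the proofs of Theorems~\ref{main} and~\ref{density}}

Suppose that we wish to apply Proposition~\ref{step} $d$ times, with exponents bounded by an integer $K$. We may use the dimensions $n_d=1$ and $n_s=(n_{s+1}+1)^K$. Since $n_s+1\le(n_{s+1}+1)^{2K}$, they satisfy
\begin{equation}\label{dimensions}
n_0\le2^{(2K)^d}.
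\end{equation}

\begin{proof}[Proof of Theorem~\ref{density}]
Apply Proposition~\ref{step} to the given set, then to the set which it produces, and so on. After $s$ steps we have a subspace $V_s:[3]^s\times[3]^{n_s}\to[3]^n$ and a set $Y_s\subseteq[3]^{n_s}$ of density at least $\delta^{6^s}$, such that $V_s([3]^s\times Y_s)$ lies in the given set. Any point of $Y_d$ gives a $d$-dimensional subspace. The bound follows from~\eqref{dimensions} with $K=\lceil\exp_2(\delta^{-C_06^d})\rceil$.
\end{proof}

Between two applications of the proposition we are free to pass to any dense subset. For colorings, this freedom pays for a fourth letter.

\begin{lemma}\label{four}
There is an absolute constant $C_4$ such that $\HJ(4,r)\le\exp_5(C_4r)$ for all $r\ge2$.
\end{lemma}
\begin{proof}
Take $d=r$ and $K=\lceil\exp_2(r^{C_07^r})\rceil$ in~\eqref{dimensions}, so that $n_0\le\exp_5(C_4r)$. Let $\chi$ be an $r$-coloring of $[4]^{n_0}$. A subspace over $[3]$ is also a subspace over $[4]$, if we let its variables take the value $4$.

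For $s=0,\dots,r$, we construct a subspace $V_s$ of dimension $s+n_s$, a set $Y_s\subseteq[3]^{n_s}$ of density at least $r^{-7^s}$, and a color $\chi_s$, such that
\begin{equation}\label{focus}
\chi\big(V_s(4^p,u,w)\big)=\chi_p\qquad\text{for all }0\le p\le s,\ u\in[3]^{s-p},\ w\in Y_s.
\end{equation}
Here $4^p$ denotes $p$ copies of the letter $4$. Let $V_0$ be the identity, and let $Y_0$ be the largest color class in $[3]^{n_0}$.

Given $V_s$ and $Y_s$, apply Proposition~\ref{step} to $Y_s$. It gives a subspace $W$ and a set $Y'\subseteq[3]^{n_{s+1}}$ of density at least $r^{-6\cdot7^s}$. Put $V_{s+1}(v,a,w)=V_s(v,W(a,w))$. Then~\eqref{focus} holds for $V_{s+1}$ whenever $p\le s$ and $w\in Y'$. Color each $w\in Y'$ by $\chi(V_{s+1}(4^{s+1},w))$. Let $Y_{s+1}$ be the largest class, and let $\chi_{s+1}$ be its color.

Among the $r+1$ colors $\chi_0,\dots,\chi_r$, we have $\chi_p=\chi_q$ for some $p<q$. For any $w\in Y_r$, the line
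\[
\ell(x)=V_r(4^p,x^{q-p},1^{r-q},w)
\]
has color $\chi_p$ at $x=1,2,3$ and color $\chi_q$ at $x=4$.
\end{proof}

It remains to use this bound in place of the pigeonhole principle in Shelah's argument.

\begin{lemma}\label{shelah-step}
There is an absolute constant $C_5$ such that, if $n\ge\max\{\HJ(t,r,d),\,t+3,\,r,\,C_5\}$, then $\HJ(t+3,r,d)\le T(10n)$.
\end{lemma}
\begin{proof}
Put $S_0=n$, and for $1\le i\le n$ let
\[
N_i=\HJ\big(4,r^{(t+3)^{S_{i-1}}}\big),\qquad S_i=S_{i-1}+N_i.
\]
For $S\ge n$ we have $r^{(t+3)^S}\le\exp_3(S)$. Lemma~\ref{four} then gives $S_i\le\exp_9(S_{i-1})$, so $S_n\le\exp_{9n}(n)\le T(10n)$.

Let $\chi$ be an $r$-coloring of $[t+3]^{N_1}\times\dots\times[t+3]^{N_n}$, and put $B=\{t,t+1,t+2,t+3\}$. We choose lines $\ell_n,\dots,\ell_1$ in the factors, in that order. Suppose that $\ell_{i+1},\dots,\ell_n$ have been chosen. Color each $x\in B^{N_i}$ by the list of all the values
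\[
\chi\big(y,x,\ell_{i+1}(a_{i+1}),\dots,\ell_n(a_n)\big),\qquad y\in[t+3]^{N_1+\dots+N_{i-1}},\quad a_{i+1},\dots,a_n\in[t+3].
\]
There are at most $r^{(t+3)^{S_{i-1}}}$ lists, so $B^{N_i}$ contains a monochromatic line $\ell_i$. Extend it by letting its variable range over $[t+3]$.

The coloring $\chi'(a)=\chi(\ell_1(a_1),\dots,\ell_n(a_n))$ of $[t+3]^n$ is unchanged when a letter of $B$ is replaced by another letter of $B$. Choose a $d$-dimensional subspace of $[t]^n$ on which $\chi'$ is constant. It remains monochromatic when its variables range over $[t+3]$, since every new letter may be replaced by $t$. Its image under $(\ell_1,\dots,\ell_n)$ is the required subspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For the first bound take $t_0=4$ and $d=1$, and for the second take $t_0=3$. Let
\[
m_0=\max\{\HJ(t_0,r,d),\,7,\,r,\,\lceil C_5\rceil\},\qquad m_{j+1}=T(10m_j).
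\]
By Lemma~\ref{shelah-step} and induction, $\HJ(t_0+3j,r,d)\le m_j$. Since $20T(10m)\le T(20m)$, we have $20m_j\le T^j(20m_0)$.

In the first case, Lemma~\ref{four} gives $20m_0\le\exp_5(Cr)$. In the second, Theorem~\ref{density}, applied to the largest color class, gives $20m_0\le\exp_3(r^{C^d})$. The last assertion of the theorem follows because $\HJ(t,2)$ is nondecreasing in $t$ and $2\uparrow\uparrow\uparrow j=T^j(1)$.
\end{proof}

\end{document}
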